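\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypo}[theorem]{Hypothesis}
\numberwithin{equation}{theorem}

\newcommand\AAA{\mathbb{A}}
\newcommand\KK{\mathbb{K}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\calD{\mathcal{D}}
\newcommand\calE{\mathcal{E}}
\newcommand\calG{\mathcal{G}}
\newcommand\calL{\mathcal{L}}
\newcommand\calO{\mathcal{O}}
\newcommand\calR{\mathcal{R}}
\newcommand\del{\partial}
\newcommand\tM{\widetilde{M}}
\newcommand\tD{\widetilde{\mathcal{D}}}

\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\inte}{int}
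\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rig}{rig}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Optimal bounds for rigid cohomology with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Kedlaya proved that the rigid cohomology of an overconvergent $F$-isocrystal is finite dimensional. We bound the dimension, and on affine space the bound is optimal: if the isocrystal has ramification breaks $d_1, \dots, d_r$ at the generic point of the hyperplane at infinity, then $\dim H^i \leq \sum_l \max\{0, d_l-1\}^i$ for $i \geq 1$. On any smooth quasi-projective variety, we bound the sum of the Betti numbers by the volumes of $r$ divisors formed from the breaks. On smooth affine varieties the same bounds hold for every overconvergent isocrystal, with no Frobenius structure and no condition on exponents, for the Hausdorff quotient of rigid cohomology. We deduce that the compactly supported Betti numbers of a subscheme of $\AAA^n$ defined by any number of equations of degree at most $d$ add up to at most $(2d-1)^n$.
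\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Finiteness in rigid cohomology: an overview}

The main theorem of Kedlaya's paper \cite{ked} states that the rigid cohomology of a variety of characteristic $p>0$, with coefficients in an overconvergent $F$-isocrystal, is finite dimensional. Its proof is an induction on dimension based on the $p$-adic local monodromy theorem. At each step the base is shrunk by an uncontrolled amount, so the proof does not estimate the dimension. The Frobenius structure is also essential to the statement. For suitable Liouville numbers $\alpha \in \ZZ_p$, the connection $d + \alpha\,dx/x$ on $\mathbb{G}_m$ has infinite dimensional $H^1$, because the exact forms are not a closed subspace.

In this paper we replace finiteness by an explicit inequality, which depends on the isocrystal only through its ramification at the generic points of the boundary. On affine space the inequality is best possible in every degree. We prove it for the quotient of the closed forms by the closure of the exact forms, and in that form it needs no Frobenius structure.

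\subsection{The main results}

Let $k$ be a perfect field of characteristic $p>0$, and let $K$ be a complete discretely valued field of characteristic $0$ with residue field $k$. If $\calE$ is an overconvergent isocrystal on a smooth affine $k$-scheme $X$, then $H^i_{\rig}(X/K,\calE)$ carries a natural topology. We write $b_i(X,\calE)$ for the dimension of its maximal Hausdorff quotient. When $\calE$ has a Frobenius structure, we simply have
\[
b_i(X,\calE) = \dim_K H^i_{\rig}(X/K,\calE)
\]
(Lemma~\ref{lem:hausdorff}), and in that case we use the notation for all $X$.

Along each prime divisor of a normal compactification of $X$, an isocrystal of rank $r$ has $r$ \emph{breaks}. These nonnegative rational numbers measure wild ramification at the generic point of the divisor; their definition is recalled in Section~\ref{subsec:breaks}. For a real number $d$, put $d_+ = \max\{0,d\}$.

\begin{theorem} \label{thm:affine}
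Let $\calE$ be an overconvergent isocrystal on $\AAA^n_k$, with breaks $d_1, \dots, d_r$ along the hyperplane at infinity. Then
\begin{equation} \label{eq:single}
b_i(\AAA^n,\calE) \leq \sum_{l=1}^r (d_l-1)_+^{\,i} \qquad (i = 1, \dots, n).
\end{equation}
Moreover, for every real $\tau>0$,
\begin{equation} \label{eq:joint}
\sum_{i=0}^n b_i(\AAA^n,\calE)\, \tau^{n-i} \leq \sum_{l=1}^r \max\{\tau, d_l-1\}^n.
\end{equation}
In particular, if $d>1$ and all breaks are at most $d$, then
\begin{equation} \label{eq:simplex}
\sum_{i=0}^n \frac{b_i(\AAA^n,\calE)}{(d-1)^i} \leq r.
\end{equation}
\end{theorem}

These bounds are optimal even among $F$-isocrystals (Proposition~\ref{prop:sharp}). Equality occurs in \eqref{eq:single} for every $i$ and every list of breaks which are zero or integers prime to $p$. If $d \geq 2$ is an integer prime to $p$, the simplex \eqref{eq:simplex} is exactly the convex hull of the possible vectors $(b_0, \dots, b_n)$.

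Now let $X$ be a smooth dense open subscheme of a normal projective variety $\overline{X}$ of dimension $n$. For $l = 1, \dots, r$, let $\Sigma_l(\calE)$ be the divisor on $\overline{X}$ whose coefficient along each prime divisor is the $l$-th smallest break of $\calE$ there. It is supported outside $X$. The volume of a Weil divisor $D$ with real coefficients is
\[
\vol(D) = \limsup_{m \to \infty} \frac{n!\, h^0(mD)}{m^n}, \qquad
h^0(D) = \dim_k \{f \in k(X): \divi(f) + D \geq 0\}.
\]

\begin{theorem} \label{thm:general}
There is a divisor $C$ on $\overline{X}$, depending only on $X \subseteq \overline{X}$, with the following property. Let $\calE$ be an overconvergent isocrystal of rank $r$ on $X$, and suppose either that $X$ is affine or that $\calE$ has a Frobenius structure. Then
\[
\sum_i b_i(X,\calE) \leq (2^{n+1}-1) \sum_{l=1}^r \vol(\Sigma_l(\calE) + C).
\]
If $X$ is affine and \'etale over $\AAA^n_k$, the factor $2^{n+1}-1$ may be omitted.
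\end{theorem}

Our last result allows arbitrary singularities.

\begin{theorem} \label{thm:singular}
Let $Y \subseteq \AAA^n_k$ be a closed subscheme defined by any number of polynomials of degree at most $d$, where $d \geq 1$ is an integer. Let $\calE$ be an overconvergent $F$-isocrystal of rank $r$ on $\AAA^n_k$ whose breaks at infinity are at most $2d$. Then
\[
\sum_i \dim_K H^i_{c,\rig}(Y/K,\calE) \leq r\,(2d-1)^n.
\]
\end{theorem}

Suppose $k$ is finite. By the trace formula \cite{els}, the zeta function of $Y$ has at most $(2d-1)^n$ zeros and poles in all. In the same way, \eqref{eq:simplex} shows that the $L$-function of the exponential sums of any polynomial of degree $d \geq 2$ in $n$ variables has at most $(d-1)^n$ zeros and poles. This is the number found by Deligne \cite[\S 8]{deligne} when $p \nmid d$ and the leading form is nonsingular.

\subsection{Previously known cases}

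The theorem of \cite{ked} has been extended to a formalism of six operations by Caro and Tsuzuki \cite{ct}. More recently, Liu \cite{liu} has proved an analogue over Laurent series fields, and Qin \cite{qin} has developed a stack-theoretic formalism which includes isocrystals without Frobenius structure. The following are the closest quantitative results known to us.
\begin{itemize}
\item
On curves, the index formula of Christol and Mebkhout \cite{cm} computes the Euler characteristic under a non-Liouville hypothesis, which holds for $F$-isocrystals. On $\AAA^1$ it reads $b_1 - b_0 = \sum_l (d_l-1)$. Under that hypothesis it gives Theorem~\ref{thm:affine} for $n=1$.
\item
Caro \cite{caro} proved $p$-adic analogues of the Betti number estimates of Beilinson, Bernstein and Deligne.
\item
For $\ell$-adic sheaves, Hu and Teyssier \cite{ht} bound the Betti numbers by the rank times a polynomial in the largest logarithmic conductor; see also \cite{sffk} for bounds in terms of complexity. Theorems~\ref{thm:affine} and~\ref{thm:general} are $p$-adic statements of this kind, in which each break contributes separately.
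\item
For constant coefficients and exponential sums, there are bounds of Bombieri \cite{bombieri}, Katz \cite{katz-sums}, and Wan and Zhang \cite{wz}. Those of Wan and Zhang have the correct order $d^n$ in the degree. The bound in Theorem~\ref{thm:singular} does not involve the number of equations, and has the shape of Milnor's bound for real varieties \cite{milnor}.
\end{itemize}

\subsection{An approach through counting}

Our model is Bernstein's proof that holonomic modules over the Weyl algebra have finite dimensional de Rham cohomology \cite{bernstein}, \cite[Chapter~1]{bjork}. In one variable, an element of the kernel of $\del$ produces independent sections when multiplied by powers of $x$. An element of the cokernel does the same when differentiated. In $n$ variables, each cohomology class thus accounts for a number of sections of order $m^n$, with poles of order $O(m)$. One then counts the sections with such poles.

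The count makes no literal sense for overconvergent functions, whose poles have infinite order. It does make sense to finite $p$-adic precision, but then the independence must also be established to finite precision. The convergence condition on an isocrystal makes this possible: the operators $\del^m/m!$ have norm $e^{o(m)}$, so we may use them for $m$ much larger than the number of digits retained. We handle the bookkeeping with an ultrafilter, in the manner of Robinson's asymptotic fields \cite{lr}. The final count is a form of Siegel's lemma, applied once for each break, at radii successively closer to the boundary.

Two further ideas are borrowed. Restriction to a generic linear subspace follows Deligne's weak Lefschetz theorem \cite[Appendix]{katz-affine}. Replacing equations $f_j = 0$ by the exponential of $\sum_j y_j f_j$ is due to Dwork; see \cite{bb} for its form in rigid cohomology.

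\subsection{Structure of the paper}

Chapter~\ref{sec:prelim} collects the norms on an isocrystal, in the interior and at the boundary, and recalls the breaks.

Chapter~\ref{sec:limit} attaches to an isocrystal a module $\tM$ of approximate sections, whose cohomology detects the Hausdorff quotient of rigid cohomology.

Chapter~\ref{sec:count} contains the independence lemma and the counting argument. Their outcome is a single inequality between volumes, Theorem~\ref{thm:count}.

Chapter~\ref{sec:final} deduces the main results from that inequality and gives the examples of equality.

\subsection{Further remarks}

We note the limits of these results. The bounds on Hausdorff quotients do not use the local monodromy theorem. However, we rely on \cite{ked} to know that the cohomology of an $F$-isocrystal is Hausdorff, and for duality and the K\"unneth formula. Without Frobenius structure we treat only smooth affine varieties. We do not claim optimality for nonintegral breaks or nonzero breaks divisible by $p$, nor for the constants $2^{n+1}-1$ and $(2d-1)^n$.

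\section{Isocrystals and their breaks}
\label{sec:prelim}

Let $\calO$ be the ring of integers of $K$ and $\pi$ a uniformizer, and normalize $|p| = p^{-1}$. Until Chapter~\ref{sec:final}, $X$ is smooth, affine and connected of dimension $n \geq 1$. For a tuple $a$ of nonnegative integers, $|a|$ denotes the sum of its entries.

\subsection{Norms on dagger algebras}

Choose a smooth $\calO$-algebra $A_0$ lifting $\calO(X)$. Let $A^{\inte}$ be its weak completion, and put $A = A^{\inte} \otimes K$. The $\pi$-adic norm $|\cdot|$ on $A$ is multiplicative.

\begin{defn}
Write $A$ as a quotient of a ring of overconvergent power series. Following \cite[\S 2.3]{ked}, a \emph{fringe algebra} is the image $B$ in $A$ of the ring of functions on an affinoid polydisc of radius greater than $1$. The fringe algebras coming from one presentation are cofinal among all. Since $B$ is a reduced affinoid algebra, its spectral norm $\|\cdot\|_B$ is equivalent to its residue norm.

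Realize a finite projective $A$-module $M$ as a direct summand of some $A^g$, and put $M_B = M \cap B^g$. Taking the maximum over coordinates defines $|\cdot|$ on $M$ and $\|\cdot\|_B$ on $M_B$. For $B$ large, $M_B$ is a Banach space, and another realization gives equivalent norms. We give $M$ the locally convex direct limit topology of the $M_B$.
\end{defn}

\begin{lemma} \label{lem:interp}
Let $\xi: M \to K$ be a continuous linear form. For each $B$ and each rational $\delta \in (0,1]$, there is a constant $c$ such that
\begin{equation} \label{eq:interp}
|\xi(u)| \leq c\, |u|^{1-\delta} \|u\|_B^{\delta} \qquad (u \in M_B).
\end{equation}
\end{lemma}
\begin{proof}
By \cite[Proposition~2.4.2]{ked}, there is a fringe algebra $B' \supseteq B$ with $\|f\|_{B'} \leq |f|^{1-\delta} \|f\|_B^\delta$ for all $f \in B$. The form $\xi$ is bounded on $M_{B'}$.
\end{proof}

An overconvergent isocrystal $\calE$ on $X$ is given by a finite projective $A$-module $M$ with an integrable connection satisfying a convergence condition. Its rigid cohomology is the cohomology of $M \otimes \Omega^{\bullet}_{A/K}$ \cite{berthelot}, \cite{lestum}.

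\begin{defn}
We call $x_1, \dots, x_n \in A_0$ \emph{coordinates} if their reductions define an \'etale map $X \to \AAA^n_k$. Let $\del_1, \dots, \del_n$ be the dual derivations, acting on $M$ through the connection, and put $\del^{[a]} = \del^a/a!$. The $\del^{[a]}$ preserve $A^{\inte}$. By the convergence condition and the Leibniz rule, for each $\delta>0$ there is a constant $c$ such that
\begin{equation} \label{eq:conv}
|\del^{[a]} u| \leq c\, e^{\delta |a|}\, |u| \qquad (u \in M,\ a \in \ZZ_{\geq 0}^n).
\end{equation}
For a cofinal set of $B$, the $x_j$ and $\del_j$ act boundedly on $M_B$. For such $B$ there is a constant $c$ with
\begin{equation} \label{eq:fringe}
\|x^b \del^{[a]} u\|_B \leq e^{c(|a|+|b|)} \|u\|_B \qquad (u \in M_B).
\end{equation}
\end{defn}

\subsection{Hausdorff cohomology}

By definition, $b_i(X,\calE)$ is the dimension of the space of closed forms in $M \otimes \Omega^i_{A/K}$ modulo the closure of the exact forms.

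\begin{lemma} \label{lem:hausdorff}
If $\calE$ has a Frobenius structure, then $H^i_{\rig}(X/K,\calE)$ is Hausdorff.
\end{lemma}
\begin{proof}
The terms of the de Rham complex are spaces of compact type, hence so is the closed subspace $V$ of closed $i$-forms \cite[\S 1]{st}. By \cite[Theorem~1.2.1]{ked}, the exact forms have a finite dimensional complement $V'$ in $V$. The continuous surjection $(M \otimes \Omega^{i-1}_{A/K}) \oplus V' \to V$ is open, by the open mapping theorem for countable direct limits of Banach spaces \cite[Proposition~8.8]{schneider}. So the projection $V \to V'$ is continuous, and its kernel is closed.
\end{proof}

\subsection{Breaks}
\label{subsec:breaks}

Let $\overline{X}$ be a normal projective compactification of $X$, and let $Z$ be a prime divisor of $\overline{X}$ lying outside $X$. Since $k$ is perfect, we may choose $t_1, \dots, t_n \in (A_0)_{(\pi)}$ which reduce to \'etale coordinates on $\overline{X}$ at the generic point of $Z$, with $Z$ cut out by $t_1$. Let $L$ be the finite unramified extension, with residue field $k(Z)$, of the completion of $K(t_2, \dots, t_n)$ for the Gauss norm. Let $\calR_L$ be the Robba ring over $L$ in the variable $t_1$.

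The integral subring $\calR_L^{\inte}$ is henselian and weakly complete. Hence the map $\calO(X) \to k(Z)((t_1))$ lifts to an embedding $A^{\inte} \to \calR_L^{\inte}$, compatible with the $t_i$ and with the derivations $\del/\del t_i$.

\begin{defn}
For $f = \sum_i f_i t_1^i \in \calR_L^{\inte} \otimes K$ and small $s \geq 0$, put $|f|_{Z,s} = \max_i |f_i| e^{-si}$. We drop $Z$ when it is understood. The following properties are immediate from the formula.
\begin{itemize}
\item The function $s \mapsto \log |f|_s$ is convex, and $|f|_0 = |f|$ for $f \in A$.
\item If $f \in A$ and $|f| = 1$, then the reduction $\overline{f}$ satisfies
\begin{equation} \label{eq:pole}
-\ord_Z(\overline{f}) \leq s^{-1} \log |f|_s \qquad (s>0),
\end{equation}
with equality once $s$ is small enough in terms of $f$.
\item For each $B$ there are $s_0>0$ and $c$ with $|f|_s \leq c\|f\|_B$ for $f \in B$ and $s \leq s_0$.
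\end{itemize}
Let $F_s$ be the completion of $L(t_1)$ for $|\cdot|_s$. Let $V$ be a finite dimensional $F_s$-vector space with an integrable connection in the variables $t_1, \dots, t_n$. Its \emph{radius} is the supremum of those $\theta \leq 1$ for which $\theta^{|a|}$ times the operator norm of $t^a (\del/\del t)^{[a]}$ is bounded in $a$. Equivalently, it is the largest $\theta \leq 1$ such that the Taylor series of $V$ converges for $\max_i |t'_i/t_i-1| < \theta$.
\end{defn}

The convergence condition implies that $M \otimes \calR_L$ is solvable at $1$. So the following theorem of Kedlaya \cite[Theorem~2.7.2]{swan1} applies; it extends the decomposition theorem of Christol and Mebkhout and uses no Frobenius structure.

\begin{theorem} \label{thm:breaks}
There is a unique decomposition $M \otimes \calR_L = \bigoplus_\beta M_\beta$ of modules with connection, indexed by nonnegative rational numbers, such that for all small $s>0$ every nonzero subquotient of $M_\beta \otimes F_s$ has radius $e^{-s\beta}$.
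\end{theorem}

\begin{defn}
The \emph{breaks} $\beta_{Z,1} \leq \dots \leq \beta_{Z,r}$ of $\calE$ along $Z$ are the numbers $\beta$, each repeated according to the rank of $M_\beta$. They do not depend on the choices made, and are unchanged by duality and by finite extension of $K$; see \cite{swan1}, \cite{swan2}. They vanish if $\calE$ extends across the generic point of $Z$. We put $\Sigma_l = \Sigma_l(\calE) = \sum_Z \beta_{Z,l} Z$. On a variety which is not affine, we define the breaks by restricting to dense affine open subschemes.
\end{defn}

We will differentiate with respect to global coordinates $x_j$, and not the $t_i$. The change of variables costs a fixed divisor.

\begin{lemma} \label{lem:taylor}
Let $x_1, \dots, x_n$ be coordinates. There are real numbers $c_{Z,j}$, independent of $\calE$, such that for all small $s>0$,
\begin{equation} \label{eq:cj}
|\del^{[a]} t_i|_s \leq \exp\Big(s \sum_j c_{Z,j} a_j\Big) |t_i|_s \qquad \text{for all $a$ and $i$.}
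\end{equation}
Given any such numbers, if $V$ has radius at least $e^{-s\beta}$ and $\delta>0$, then there is a constant $c$ with
\[
|\del^{[a]} v| \leq c \exp\Big(s \sum_j (\beta + c_{Z,j} + \delta) a_j \Big) |v| \qquad (v \in V).
\]
\end{lemma}
\begin{proof}
The elements $\del^{[a]}(t_i)/t_i$ have norm at most $1$ at $s=0$, because the $x_j$ are \'etale coordinates. At a fixed small $s_0>0$ they have norm at most $e^{c|a|}$ for some $c$. Convexity gives \eqref{eq:cj} with $c_{Z,j} = c/s_0$.

The Taylor series $\sum_a \del^{[a]}(v) \mathsf{X}^a$ is obtained from the Taylor series of $v$ in the variables $t_i$ by substituting $t'_i - t_i = \sum_{a \neq 0} \del^{[a]}(t_i) \mathsf{X}^a$. Give $\mathsf{X}_j$ the norm $\exp(-s(\beta + c_{Z,j}+\delta))$. Then \eqref{eq:cj} shows that $t'_i/t_i - 1$ has Gauss norm at most $e^{-s(\beta+\delta)}$, which is less than the radius of $V$. So the substituted series has Gauss norm at most $c|v|$, as claimed.
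\end{proof}

We write $C_j = \sum_Z c_{Z,j} Z$, and we write $P_j$ for the divisor of poles of the reduction of $x_j$. Let $Z_\infty$ be the sum of the prime divisors outside $X$.

\subsection{Monomial divisors}
\label{subsec:monomial}

Suppose $X = \AAA^n$, and that $-\ord_Z$ is the weighted degree in which $x_j$ has weight $w_j \in \ZZ_{\geq 0}$, with some weight, say $w_1$, equal to $1$. We may take $t_1 = 1/x_1$ and $t_j = x_j/x_1^{w_j}$ for $j>1$. Then $|\cdot|_s$ is the Gauss norm with $|x_j|_s = e^{sw_j}$, so \eqref{eq:cj} holds with
\[
c_{Z,j} = -w_j.
\]
An invertible monomial substitution preserves the polydiscs $\max_i |t'_i/t_i-1| < \theta$. Hence radii may be computed with the $x_j$ in place of the $t_i$.

Suppose $K$ contains $\varpi$ with $\varpi^{p-1} = -p$. For $f \in k[x_1, \dots, x_n]$, let $\calL(f)$ be the pullback along $f$ of Dwork's $F$-isocrystal on $\AAA^1$. If $f$ has weighted degree at most $d$, choose a lift of $f$ over $\calO$ with the same property. The Taylor series of $\calL(f)$ is $\exp(\varpi(f(x')-f(x)))$, which converges for $\max_j |x'_j/x_j-1| < e^{-sd}$. So the break of $\calL(f)$ along $Z$ is at most $d$.

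\section{Approximate sections}
\label{sec:limit}

\subsection{Moderate and negligible sequences}

Fix a nonprincipal ultrafilter on the set of positive integers $\nu$. All limits in $\nu$ are taken along it, and ``for large $\nu$'' means for all $\nu$ in some member of it. Fix also integers $N_\nu \geq \nu$, which specify the precision. We often omit the index $\nu$.

\begin{defn}
A sequence $(c_\nu)$ of nonnegative real numbers is \emph{moderate} if $\lim N_\nu^{-1} \log c_\nu \leq 0$, and \emph{negligible} if this limit is negative (possibly $-\infty$). A sequence $(m_\nu)$ is \emph{admissible} if $\lim m_\nu/(\nu N_\nu) \leq 0$.

Let $\KK$ be the ring of sequences in $K$ of moderate norm, modulo those of negligible norm. It is a field containing $K$.
\end{defn}

The sequence $(N_\nu)$ is admissible, and a nonnegative admissible sequence is moderate. For every positive admissible $m$ there is an admissible sequence of integers $m'$ with $m/m' \to 0$, namely $m'_\nu = \lceil (m_\nu \nu N_\nu)^{1/2} \rceil$.

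\begin{defn}
Let $\calD_n = K[x_1, \dots, x_n, \del_1, \dots, \del_n]$ be the Weyl algebra. The monomials $x^b\del^{[a]}$ are a $\ZZ$-basis of a subring, and the monomials $\del^{[a]}x^b$ are another $\ZZ$-basis of the same subring. The largest absolute value of a coefficient, in either basis, is therefore a submultiplicative norm on $\calD_n$. Give these monomials the degree $|a|+|b|$. Let $\tD_n$ be the $\KK$-algebra of sequences in $\calD_n$ of admissible degree and moderate norm, modulo those of negligible norm.
\end{defn}

For admissible sequences $m, e$ of nonnegative integers, we thus have elements $\del_j^{[m]}$ and $x_j^e$ of $\tD_n$.

\begin{lemma} \label{lem:weyl}
Write $x = x_j$ and $\del = \del_j$, and let $m,e$ be admissible sequences of nonnegative integers.
\begin{enumerate}
\item[(a)] An element of $\tD_n$ represented by operators in $\del\calD_n$ lies in $\del\tD_n$. The same holds for $\calD_n\del$ and $\tD_n\del$.
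\item[(b)] The element $\binom{m+e}{m}$ of $\KK$ is nonzero.
\item[(c)] If $Q$ is a $\tD_n$-module, $u \in Q$ and $\del^{[m]}u = 0$, then $x^e u \in \del Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), note that $\del^{[a]} = a^{-1}\del\,\del^{[a-1]}$, and that the $p$-adic absolute value of $a^{-1}$ is at most $a$. For (b), the $p$-adic absolute value of a nonzero binomial coefficient $\binom{a}{b}$, with $a \geq 1$, is at least $1/a$. For (c), we use the first of the congruences
\begin{equation} \label{eq:cong}
x^b\del^{[a]} \equiv (-1)^a \tbinom{b}{a} x^{b-a} \pmod{\del\calD_n}, \qquad
\del^{[a]}x^b \equiv \tbinom{b}{a} x^{b-a} \pmod{\calD_n\del}.
\end{equation}
By (a), it gives $0 = x^{m+e}\del^{[m]}u \equiv \pm\binom{m+e}{m} x^e u$ modulo $\del Q$. Now apply (b).
\end{proof}

\subsection{The module $\tM$}

\begin{hypo} \label{hypo:N}
Each of our arguments involves finitely many isocrystals, coordinate systems and continuous linear forms, which can be named in advance. For these, and for a cofinal sequence of fringe algebras, take $\delta = 1/\nu$ in \eqref{eq:interp} and \eqref{eq:conv}. We assume that the resulting sequences of constants are moderate. As there are only countably many such sequences, this holds if $N_\nu$ grows quickly enough.
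\end{hypo}

\begin{defn}
Let $M$ be a finite projective $A$-module. Consider the sequences $(u_\nu)$ which lie in a single $M_B$, with $\log \|u_\nu\|_B$ admissible and $|u_\nu|$ moderate. Let $\tM$ be the $\KK$-vector space of these sequences, modulo those for which $|u_\nu|$ is negligible.
\end{defn}

The construction is functorial in $A$ and $M$. If $M$ is an overconvergent isocrystal, we may apply it termwise to the de Rham complex; we denote the cohomology of the result by $H^i(\tM)$. Given coordinates, \eqref{eq:conv}, \eqref{eq:fringe} and Hypothesis~\ref{hypo:N} make $\tM$ a $\tD_n$-module, because $e^{m_\nu/\nu}$ is moderate for admissible $m$. Then $H^i(\tM)$ is the cohomology of the Koszul complex of $\del_1, \dots, \del_n$.

\begin{remark} \label{rem:truncate}
Elements of $\tM$ can be truncated. Fix a presentation of $A$, and lift the coordinates of $u_\nu$ to series of norm $O(\|u_\nu\|_B)$ on a polydisc of radius $\rho>1$. Discarding terms of degree greater than $m_\nu$ changes these coordinates by $O(\rho^{-m_\nu}\|u_\nu\|_B)$ in the norm $|\cdot|$. This is negligible for a suitable admissible $m$. Applying the projector $A^g \to M$ then gives another representative of the same element of $\tM$.
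\end{remark}

\begin{prop} \label{prop:compare}
Let $b$ be an integer with $b \leq b_i(X,\calE)$. If $N_\nu$ grows quickly enough, then $\dim_{\KK} H^i(\tM) \geq b$.
\end{prop}
\begin{proof}
By the Hahn--Banach theorem \cite[\S 9]{schneider}, there are closed $i$-forms $v_1, \dots, v_b$ and continuous linear forms $\xi_1, \dots, \xi_b$ on $M \otimes \Omega^i_{A/K}$ which kill the exact forms and are dual to the $v_\alpha$. Include the $\xi_\alpha$ in Hypothesis~\ref{hypo:N}. If $\log\|u_\nu\|_B$ is admissible, then $\|u_\nu\|_B^{1/\nu}$ is moderate. So by \eqref{eq:interp}, $\xi_\alpha(u_\nu)$ is moderate or negligible whenever $|u_\nu|$ is. Thus each $\xi_\alpha$ induces a linear form $H^i(\tM) \to \KK$, and these forms are dual to the classes of the constant sequences $v_\alpha$.
\end{proof}

It therefore suffices to bound $\dim_{\KK} H^i(\tM)$ independently of $(N_\nu)$.

\begin{lemma} \label{lem:cech}
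Let $f_0, \dots, f_n \in A_0$ have nonzero reductions which generate the unit ideal of $\calO(X)$. For nonempty $I \subseteq \{0, \dots, n\}$, let $M_I$ be the restriction of $M$ to the open subscheme where $f_I = \prod_{j \in I} f_j$ is invertible. Then
\[
\sum_i \dim_{\KK} H^i(\tM) \leq \sum_I \sum_i \dim_{\KK} H^i(\tM_I).
\]
\end{lemma}
\begin{proof}
The map $\tM \to \tM_I$ is injective, because restriction is an isometry for $|\cdot|$. By Remark~\ref{rem:truncate}, $\tM_I$ is the union of the $f_I^{-m}\tM$ over admissible $m$. Hence the augmented \v{C}ech complex of the $\tM_I$ is the filtered direct limit of the Koszul complexes of $f_0^m, \dots, f_n^m$ on $\tM$.

Write $1 = \sum_j f_j g_j$ with $g_j \in A^{\inte}$, and raise this equation to the power $(n+1)m$. We obtain $1 = \sum_j f_j^m g_{j,m}$ with $|g_{j,m}| \leq 1$ and $\log \|g_{j,m}\|_B \leq cm$. So the $g_{j,m}$ act on $\tM$, and the Koszul complexes are exact. The same argument applies to each $M \otimes \Omega^i_{A/K}$, and the spectral sequence of the resulting double complex gives the inequality.
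\end{proof}

\subsection{Iterated kernels and cokernels}

\begin{defn}
Let $Q$ be a $\tD_n$-module and let $S \subseteq \{1, \dots, n\}$. For $j = 1, \dots, n$ in turn, pass to the cokernel of $\del_j$ if $j \in S$, and to the kernel of $\del_j$ if $j \notin S$. The result is a subquotient of $Q$, denoted $Q^S$.
\end{defn}

\begin{lemma} \label{lem:iterated}
The Koszul cohomology of $Q$ satisfies $\dim H^i(Q) \leq \sum_{\#S = i} \dim Q^S$.
\end{lemma}
\begin{proof}
The kernel $Q'$ and cokernel $Q''$ of $\del_1$ are modules over $\tD_{n-1}$ in the remaining variables. There is an exact sequence $H^i(Q') \to H^i(Q) \to H^{i-1}(Q'')$, so the claim follows by induction on $n$.
\end{proof}

\subsection{Restriction to a generic linear subspace}

This section is needed only for \eqref{eq:single}. It shows that after adding parameters, a single set $S$ accounts for all of $H^i$.

\begin{lemma} \label{lem:lefschetz}
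Let $M$ be an overconvergent isocrystal on an affine space, whose coordinates are $x_1, \dots, x_j$ and possibly some others. Let $M'$ be its pullback to the affine space with additional coordinates $z_1, \dots, z_{j-1}$, and put $\del'_h = \del_h + z_h\del_j$ for $h<j$. Then the restriction map of Koszul cohomology groups
\[
H^i(\del_1, \dots, \del_j; \tM) \to H^i(\del'_1, \dots, \del'_{j-1}; \tM')
\]
is injective for $i \leq j-1$.
\end{lemma}
\begin{proof}
The map to $H^i(\del_1, \dots, \del_j; \tM')$ is injective, since setting $z=0$ gives a retraction. Now replace the coordinate $x_j$ by $z_0 = x_j - \sum_{h<j} z_h x_h$. The derivations dual to $x_1, \dots, x_{j-1}, z_0$ are $\del'_1, \dots, \del'_{j-1}, \del_j$. Write $G^i$ for the target of the map in the statement. We have an exact sequence
\[
G^{i-1} \stackrel{\del_j}{\longrightarrow} G^{i-1} \to H^i(\del_1, \dots, \del_j; \tM') \to G^i,
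\]
and $G^{i-1}$ is a $\tD_1$-module in the variable $z_0$. By Lemma~\ref{lem:weyl}(c), it suffices to show that each element of $G^{i-1}$ is killed by $\del_j^{[m']}$ for some admissible $m'$.

Let $y_1, \dots, y_j$ be indeterminates, and put $\zeta_h = z_h + y_h/y_j$ for $1 \leq h < j$. The Koszul complex of the $\zeta_h$ on $\ZZ[\zeta_1, \dots, \zeta_{j-1}]$ has a contracting homotopy $\eta$ in cohomological degrees less than $j-1$, which lowers polynomial degree by one. Extend $\eta$ linearly over $\ZZ[y_1, \dots, y_j, y_j^{-1}]$. On the monomials in $z_1, \dots, z_{j-1}$ of degree at most $m+1$, its matrix entries are integer polynomials of degree at most $m+1$ in the $y_h/y_j$. So those of $\eta_m = y_j^{m+1}\eta$ are homogeneous integer polynomials of degree $m+1$ in $y_1, \dots, y_j$. Let $d'$ be the Koszul differential of the elements $y_h + z_hy_j = y_j\zeta_h$. Then
\[
d'\eta_m + \eta_m d' = y_j^{m+2}
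\]
on cochains of cohomological degree $i-1$ and of degree at most $m$ in $z$.

Substitute $\del_h$ for $y_h$, and divide by $(m+2)!$. The matrix entries of $\eta_m/(m+2)!$ become integer combinations of the operators
\[
\frac{\del^a}{(m+2)!} = (m+2)^{-1}\binom{m+1}{a_1, \dots, a_j}^{-1} \del^{[a]} \qquad (|a| = m+1).
\]
These have norm at most $(m+2)^{j+1}$, which is moderate when $m$ is admissible. By Remark~\ref{rem:truncate}, a class in $G^{i-1}$ is represented by cochains $u_\nu$ which are polynomials in $z$ of admissible degree at most $m_\nu$, with $d'u_\nu$ negligible. Then $\eta_m d'u/(m+2)!$ is negligible, and $\eta_m u/(m+2)!$ defines a cochain with coefficients in $\tM'$. Hence $\del_j^{[m+2]}u$ is a coboundary.
\end{proof}

\begin{cor} \label{cor:lefschetz}
Let $M$ be an overconvergent isocrystal on $\AAA^n$, and let $1 \leq i < n$. Let $\AAA^g$ have coordinates $z_{jh}$ for $i < j \leq n$ and $0 \leq h < j$. Define $\phi: \AAA^i \times \AAA^g \to \AAA^n$ by
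\[
\phi^*x_j = x_j \quad (j \leq i), \qquad
\phi^*x_j = z_{j0} + \sum_{h=1}^{j-1} z_{jh}\, \phi^*x_h \quad (j>i),
\]
and put $M' = \phi^*M$. Order the coordinates so that $x_1, \dots, x_i$ come first. Then $H^i(\tM)$ injects into $(\tM')^{\{1, \dots, i\}}$.
\end{cor}
\begin{proof}
Apply Lemma~\ref{lem:lefschetz} for $j = n, n-1, \dots, i+1$, each time making the change of coordinates in its proof. This gives an injection of $H^i(\tM)$ into $\tM'/(\del_1\tM' + \dots + \del_i\tM')$. It sends a closed form $v$ to the coefficient of $dx_1 \wedge \dots \wedge dx_i$ in $\phi^*v$. As $\phi^*v$ is closed, the class of this coefficient is killed by each $\del/\del z_{jh}$.
\end{proof}

\section{Counting sections}
\label{sec:count}

\subsection{Independent sections from cohomology classes}

In the algebraic argument, independence of the derivatives of a class in the cokernel is proved by dividing by $\del$ repeatedly. Here we can afford only a bounded number of divisions. We therefore replace the powers of $\del$ by operators arranged in boundedly many blocks, so that the terms within a block can be separated by multiplication.

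\begin{defn}
Let $h$ be a positive integer. In one variable, put
\[
\theta_i = (-1)^i \sum_{l=i}^{h-1} \binom{l}{i} \del^{[l]} x^{l-i}, \qquad
\theta_{qh+i} = (\del^{[h]})^q\, \theta_i \qquad (0 \leq i < h,\ q \geq 0).
\]
By \eqref{eq:cong} and the identity $\sum_l (-1)^{l-i}\binom{l}{i}\binom{e}{l} = \delta_{ei}$, we have
\begin{equation} \label{eq:theta}
x^e \theta_a \equiv \delta_{ea} \pmod{\del\calD_1} \qquad (0 \leq e < h,\ a \geq 0).
\end{equation}
For $S \subseteq \{1, \dots, n\}$ and $a \in \ZZ_{\geq 0}^n$, put
\[
\Theta_{S,a} = \prod_{j \notin S} x_j^{a_j} \prod_{j \in S} \theta_{a_j}(x_j,\del_j).
\]
This operator is an integer combination of monomials $x^b\del^{[a']}$ with
\begin{equation} \label{eq:support}
b_j = a_j,\ a'_j = 0 \quad (j \notin S), \qquad b_j < h,\ a'_j < a_j + h \quad (j \in S).
\end{equation}
\end{defn}

\begin{lemma} \label{lem:free}
Let $Q$ be a $\tD_n$-module. Let $(v_\alpha)$ be a finite family in $Q$, where $v_\alpha$ represents an element of $Q^{S_\alpha}$. Suppose that for each $S$, the elements of $Q^S$ so represented are linearly independent over $\KK$.

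Let $h$ be an admissible sequence of positive integers, and let $J$ be a positive integer not depending on $\nu$. For each $\nu$, let $(c_{\alpha,a})$ be a family in $K$ indexed by $\alpha$ and $a \in \{0, \dots, Jh-1\}^n$. Suppose that $\max |c_{\alpha,a}|$ is moderate and not negligible. Then
\[
\sum_\alpha \Big(\sum_a c_{\alpha,a}\Theta_{S_\alpha,a}\Big) v_\alpha \neq 0,
\]
where the inner sums are regarded as elements of $\tD_n$.
\end{lemma}
\begin{proof}
We use induction on $n$. For $n=0$ the claim is the independence of the $v_\alpha$. For $n>0$, write $x = x_1$, $\del = \del_1$ and $a = (a_1,a')$, and let $\Theta'_{\alpha,a'}$ be the product of the factors of $\Theta_{S_\alpha,a}$ with $j>1$. The induction hypothesis applies to the $v_\alpha$ with $1 \notin S_\alpha$ in the kernel of $\del$, and to the $v_\alpha$ with $1 \in S_\alpha$ in $Q/\del Q$.

Suppose that the sum vanishes. Write it as $u' + u''$, where $u'$ collects the terms with $1 \notin S_\alpha$. By \eqref{eq:cong} and Lemma~\ref{lem:weyl}(a), we have $\del^{[Jh]}u' = 0$.

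Suppose first that the coefficients with $1 \in S_\alpha$ do not form a negligible family. Divide them into $J$ blocks according to the value of $\lfloor a_1/h \rfloor$, and let $q$ be the first value whose block is not negligible. The earlier blocks contribute zero, so $u'' = (\del^{[h]})^q w$, where
\[
w = \sum_{\alpha:\, 1 \in S_\alpha} \Big(\sum_{a_1 \geq qh} \sum_{a'} c_{\alpha,a}\, \theta_{a_1-qh}\,\Theta'_{\alpha,a'}\Big) v_\alpha.
\]
Since $u'' = -u'$, Lemma~\ref{lem:weyl}(b) gives $\del^{[(J+q)h]}w = 0$. Choose $e = e_\nu$ with $0 \leq e < h$ so that a largest coefficient in block $q$ has $a_1 = qh+e$. By Lemma~\ref{lem:weyl}(c), $x^ew \in \del Q$. On the other hand, \eqref{eq:theta} and Lemma~\ref{lem:weyl}(a) give
\[
x^e w \equiv \sum_{\alpha:\, 1 \in S_\alpha} \Big(\sum_{a'} c_{\alpha,(qh+e,a')}\,\Theta'_{\alpha,a'}\Big) v_\alpha \pmod{\del Q}.
\]
This contradicts the induction hypothesis for $Q/\del Q$.

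So the coefficients with $1 \in S_\alpha$ form a negligible family. Then $u'' = 0$, hence $u' = 0$, and the remaining coefficients do not form a negligible family. Choose $e = e_\nu$ so that a largest one has $a_1 = e$, and put
\[
T = \sum_{l=e}^{Jh-1} \binom{l}{e} (-x)^{l-e}\del^{[l]} \in \tD_n.
\]
By \eqref{eq:cong}, $Tx^{a_1} \equiv \delta_{ea_1}$ modulo $\calD_n\del$ for $a_1 < Jh$. Therefore
\[
0 = Tu' = \sum_{\alpha:\, 1 \notin S_\alpha} \Big(\sum_{a'} c_{\alpha,(e,a')}\,\Theta'_{\alpha,a'}\Big) v_\alpha,
\]
which contradicts the induction hypothesis for the kernel of $\del$.
\end{proof}

\subsection{An inequality between volumes}

We write $\Vol$ for Lebesgue measure on $\RR^n$, and $D_+$ for the positive part of a divisor $D$, taken coefficientwise. The divisors $\Sigma_l$, $C_j$, $P_j$ and $Z_\infty$ are those of Section~\ref{subsec:breaks}.

\begin{theorem} \label{thm:count}
Suppose that $X$ has coordinates $x_1, \dots, x_n$, and let $M$ be an overconvergent isocrystal of rank $r$ on $X$. For each $S \subseteq \{1, \dots, n\}$, let $\Delta_S \subset \RR_{\geq 0}^n$ be a compact convex set, possibly empty. Let $D_1, \dots, D_r$ be effective real divisors supported on $Z_\infty$ such that
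\begin{equation} \label{eq:condition}
\sum_{j \notin S} a_j P_j + \sum_{j \in S} a_j (\Sigma_l + C_j)_+ \leq D_l
\end{equation}
for all $l$, all $S$ and all $a \in \Delta_S$. Then for every $\epsilon>0$,
\[
n! \sum_S \Vol(\Delta_S) \dim_{\KK} \tM^S \leq \sum_{l=1}^r \vol(D_l + \epsilon Z_\infty),
\]
where the sum is over those $S$ with $\Vol(\Delta_S)>0$.
\end{theorem}
\begin{proof}
Suppose not. Then there is a finite family $(v_\alpha)$ in $\tM$ as in Lemma~\ref{lem:free} with
\begin{equation} \label{eq:toomany}
n! \sum_\alpha \Vol(\Delta_{S_\alpha}) > \sum_l \vol(D_l + \epsilon Z_\infty).
\end{equation}
We will construct a relation forbidden by that lemma.

Represent the $v_\alpha$ by sequences in a common $M_B$. Choose an admissible sequence of integers $h \geq N$ with $\log \max\{1, \|v_\alpha\|_B\} = o(h)$ for all $\alpha$. Put $m = \Lambda h$, where $\Lambda$ is a large integer to be chosen independently of $\nu$. Let $W$ be the space of families $c = (c_{\alpha,a})$ in $K$ indexed by $a \in m\Delta_{S_\alpha} \cap \ZZ^n$, with the maximum norm. All these $a$ lie in $\{0, \dots, Jh-1\}^n$ for some $J$ independent of $\nu$, and
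\begin{equation} \label{eq:dimW}
\dim W = m^n \sum_\alpha \Vol(\Delta_{S_\alpha}) + o(m^n).
\end{equation}
For $c \in W$, put $u(c) = \sum_{\alpha,a} c_{\alpha,a}\Theta_{S_\alpha,a}v_\alpha \in M$.

\emph{Step 1: growth at the boundary.} Fix $s_0>0$ so small that the statements of Section~\ref{subsec:breaks} apply for $0<s \leq s_0$, for all components $Z$ of $Z_\infty$ and for the finitely many fixed objects used below. Let $\pr_{Z,l}$ be the projection of $M \otimes \calR_L$ onto the sum of the $M_\beta$ with $\beta \leq \beta_{Z,l}$. It commutes with the $x_j$ and $\del_j$, and its kernel has rank at most $r-l$. Let $d_{Z,l}$ be the coefficient of $Z$ in $D_l$.

Apply Lemma~\ref{lem:taylor} to each monomial \eqref{eq:support} occurring in $\Theta_{S_\alpha,a}$, and use \eqref{eq:condition}. For $0 < \delta \leq 1$, we find
\[
|\pr_{Z,l}(u(c))|_{Z,s} \leq \gamma(s,\delta)\, e^{s(d_{Z,l}m + \gamma_0(h + \delta m))}\, |c|\, \max_\alpha \|v_\alpha\|_B.
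\]
Here $\gamma(s,\delta)$ does not depend on $\nu$, and $\gamma_0$ depends only on the divisors and the sets $\Delta_S$. Fix $\Lambda$ and $\delta$ with $\gamma_0(\Lambda^{-1}+\delta) \leq \epsilon/3$. Then for each fixed $s \in (0,s_0]$ and for large $\nu$,
\begin{equation} \label{eq:growth}
|\pr_{Z,l}(u(c))|_{Z,s} \leq e^{s(d_{Z,l} + 2\epsilon/5)m}\, |c| \qquad (c \in W).
\end{equation}

\emph{Step 2: linear forms in general position.} Choose $\lambda_1, \dots, \lambda_r$ in the dual of $M$, linearly independent over $\Frac A$, such that for all $Z$ and $l$ the map $(\lambda_{l+1}, \dots, \lambda_r)$ is injective on $\ker(\pr_{Z,l})$. To do so, start with any $r$ independent forms and apply a matrix in $\mathrm{GL}_r(K)$. Each condition holds on a nonempty Zariski open subset of $\mathrm{GL}_r$ over $\Frac \calR_L$, and $K$ is infinite, so the conditions can be met simultaneously. A nonzero minor in $\calR_L$ remains nonzero in $F_s$. Since all norms on a finite dimensional $F_s$-vector space are equivalent, we have
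\begin{equation} \label{eq:transverse}
|\lambda_l(u)|_{Z,s} \leq \gamma(s) \max\{|\pr_{Z,l}(u)|_{Z,s}, |\lambda_{l+1}(u)|_{Z,s}, \dots, |\lambda_r(u)|_{Z,s}\}.
\end{equation}

\emph{Step 3: making the coordinates small.} We construct numbers $\eta_r, \dots, \eta_1>0$ independent of $\nu$ and, for large $\nu$, subspaces $W = W_r \supseteq W_{r-1} \supseteq \dots \supseteq W_0$ such that
\begin{equation} \label{eq:flag}
\begin{gathered}
\dim (W_l/W_{l-1}) \leq h^0(m(D_l + \epsilon Z_\infty)), \\
|\lambda_l(u(c))| \leq e^{-\eta_l m}|c| \qquad (c \in W_{l-1}).
\end{gathered}
\end{equation}
Suppose that $W_l$ has been constructed, and let $c \in W_l$ and $l'>l$. The function $\lambda_{l'}(u(c))$ has norm at most $e^{-\eta_{l'}m}|c|$ at $s=0$. By \eqref{eq:growth} for $\pr_{Z,r} = \mathrm{id}$, it has norm at most $e^{\gamma_1 m}|c|$ at $s = s_0$, with $\gamma_1$ independent of $\nu$. By convexity, there is an $s \in (0,s_0]$, independent of $\nu$, such that $|\lambda_{l'}(u(c))|_{Z,s} \leq |c|$ for all $l'>l$ and all $Z$. (For $l=r$, take $s = s_0$.) As $d_{Z,l} \geq 0$, \eqref{eq:growth} and \eqref{eq:transverse} now give, for large $\nu$,
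\[
|\lambda_l(u(c))|_{Z,s} \leq e^{s(d_{Z,l}+\epsilon/2)m}\,|c| \qquad (c \in W_l).
\]

Apply the theory of elementary divisors over $\calO$ to the map $\lambda_l \circ u: W_l \to A$. It yields an orthonormal basis $(c_i)$ of $W_l$ with $\lambda_l(u(c_i)) = \sigma_i f_i$, where $\sigma_i \in K$, and where the $f_i$ with $\sigma_i \neq 0$ have norm $1$ and linearly independent reductions in $\calO(X)$. Put $\eta_l = s\epsilon/2$. If $|\sigma_i| > e^{-\eta_l m}$, then \eqref{eq:pole} gives
\[
-\ord_Z(\overline{f}_i) \leq (d_{Z,l}+\epsilon)m \qquad \text{for all $Z$.}
\]
So there are at most $h^0(m(D_l+\epsilon Z_\infty))$ such indices $i$. Let $W_{l-1}$ be the span of the other $c_i$. This proves \eqref{eq:flag}.

\emph{Step 4: conclusion.} By \eqref{eq:toomany}, \eqref{eq:dimW} and \eqref{eq:flag}, we have $W_0 \neq 0$ for large $\nu$. Choose $c \in W_0$ with $|c| = 1$. The norms $|u|$ and $\max_l |\lambda_l(u)|$ on $M$ are equivalent, as both extend to norms over the completion of $\Frac A$. Since $m \geq N$, it follows from \eqref{eq:flag} that $|u(c)|$ is negligible. Thus $u(c) = 0$ in $\tM$, contrary to Lemma~\ref{lem:free}.
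\end{proof}

\section{Betti numbers: the main results}
\label{sec:final}

\subsection{Affine space}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Order the breaks so that $d_1 \leq \dots \leq d_r$. By Proposition~\ref{prop:compare}, it suffices to prove the inequalities with $\dim H^i(\tM)$ in place of $b_i$.

We begin with \eqref{eq:joint}. Take $\overline{X} = \PP^n$, with hyperplane at infinity $Z$. By Section~\ref{subsec:monomial}, $P_j = Z$ and $C_j = -Z$. Condition \eqref{eq:condition} holds for
\[
\Delta_S = \Big\{a \geq 0: \tau^{-1}\sum_{j \notin S} a_j + \sum_{j \in S} a_j \leq 1\Big\}, \qquad
D_l = \max\{\tau, d_l-1\}\, Z.
\]
We have $n!\Vol(\Delta_S) = \tau^{n-\#S}$, and $\vol(tZ) = t^n$ for $t \geq 0$. So Theorem~\ref{thm:count} and Lemma~\ref{lem:iterated} give \eqref{eq:joint} on letting $\epsilon \to 0$. Taking $\tau = d-1$ gives \eqref{eq:simplex}, and letting $\tau \to 0$ gives \eqref{eq:single} for $i = n$.

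Now let $1 \leq i < n$, and take $\phi$ and $M'$ as in Corollary~\ref{cor:lefschetz}. Compactify $\AAA^i \times \AAA^g$ by $\PP^i \times \PP^g$, and let $Z_1, Z_2$ be the pullbacks of the two hyperplanes at infinity. We claim that the $l$-th break of $M'$ along $Z_1$ is at most $d_l$.

The norm $|\cdot|_{Z_1,s}$ is the Gauss norm in which $x_1, \dots, x_i$ have norm $e^s$ and the $z_{jh}$ have norm $1$. Each $\phi^*x_j$ has degree $1$ in $x_1, \dots, x_i$. Their parts of degree $1$ are algebraically independent over $k$, since for $j>i$ the $j$-th involves the new variable $z_{j1}$. So $\phi^*$ is an isometry from $|\cdot|_{Z,s}$ to $|\cdot|_{Z_1,s}$. If the coordinates on $\AAA^i \times \AAA^g$ undergo a relative change of norm less than $\theta \leq 1$, then so does each $\phi^*x_j$. Hence pullback along $\phi$ does not decrease radii. Thus $M' \otimes F_s$ has a submodule of dimension at least $l$ and radius at least $e^{-sd_l}$, and the claim follows from Theorem~\ref{thm:breaks}.

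Let $d^*$ be the largest break of $M'$ along $Z_2$. For the coordinates $x_1, \dots, x_i$ we may take $C_j = -Z_1$, and each $z_{jh}$ has divisor of poles $Z_2$. For $S = \{1, \dots, i\}$ and $T>0$, put
\[
\Delta_S = \Big\{a \geq 0: \sum_{j \leq i} a_j \leq 1,\ \sum_{j>i} a_j \leq T\Big\}, \qquad
D_l = (d_l-1)_+ Z_1 + (T+d^*)Z_2,
\]
and let the other convex sets be empty. Then \eqref{eq:condition} holds. We have $\Vol(\Delta_S) = T^g/(i!\,g!)$, and $\vol(aZ_1+bZ_2) = \binom{i+g}{i}a^ib^g$ for $a,b \geq 0$. So Corollary~\ref{cor:lefschetz} and Theorem~\ref{thm:count} give
\[
T^g \dim H^i(\tM) \leq (T+d^*)^g \sum_l (d_l-1)_+^{\,i}.
\]
Letting $T \to \infty$ proves \eqref{eq:single}.
\end{proof}

For the examples we assume that $K$ contains $\varpi$ and has a Frobenius lift fixing it.

\begin{prop} \label{prop:sharp}
\begin{enumerate}
\item[(a)] Let each of $d_1, \dots, d_r$ be zero or a positive integer prime to $p$, and let $1 \leq i \leq n$. Then there is an overconvergent $F$-isocrystal on $\AAA^n$ with these breaks for which \eqref{eq:single} is an equality.
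\item[(b)] Let $d \geq 2$ be an integer prime to $p$, and let $r_0, \dots, r_n$ be nonnegative integers with sum $r$. Then there is an overconvergent $F$-isocrystal of rank $r$ on $\AAA^n$, with breaks at most $d$, such that $b_i = r_i(d-1)^i$ for all $i$.
\end{enumerate}
\end{prop}
\begin{proof}
For $d>0$ prime to $p$, the isocrystal $\calL(x^d)$ on $\AAA^1$ has break $d$, and its cohomology is concentrated in degree $1$, of dimension $d-1$. For $i \geq 1$, the isocrystal $\calL_{d,i} = \calL(x_1^d + \dots + x_i^d)$ on $\AAA^n$ also has break $d$. By the K\"unneth formula \cite[Theorem~1.2.4]{ked}, its cohomology is concentrated in degree $i$, of dimension $(d-1)^i$. Let $\calL_{0,i}$ and $\calL_{d,0}$ denote the constant isocrystal. Take $\bigoplus_l \calL_{d_l,i}$ for (a), and $\bigoplus_i \calL_{d,i}^{\oplus r_i}$ for (b).
\end{proof}

\subsection{Smooth varieties}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
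Suppose first that $X$ is affine and has coordinates. Choose an effective divisor $C'$, supported on $Z_\infty$, with $C' \geq P_j$ and $C' \geq C_j$ for all $j$. It does not depend on $\calE$. Apply Theorem~\ref{thm:count} with every $\Delta_S$ equal to the standard simplex, with $D_l = \Sigma_l + C'$, and with $\epsilon = 1$. Together with Lemma~\ref{lem:iterated}, this gives
\[
\sum_i \dim H^i(\tM) \leq \sum_l \vol(\Sigma_l + C), \qquad C = C' + Z_\infty.
\]
Proposition~\ref{prop:compare} then proves the last assertion of the theorem.

In general, any finite set of closed points of $X$ lies in an affine open subscheme which has coordinates. If $X$ is affine, this subscheme may be taken principal. Choose such subschemes $U_0, \dots, U_n$ in succession, each nonempty and meeting every irreducible component of the complement of the previous ones. Then they cover $X$. Each of the $2^{n+1}-1$ intersections $U_I$ is affine, has coordinates, and is dense in $\overline{X}$. The breaks of $\calE$ along divisors meeting $X$ vanish, so restriction to $U_I$ does not change $\Sigma_l$. Let $C$ dominate the divisors found above for all of the $U_I$.

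If $X$ is affine, the result now follows from Lemma~\ref{lem:cech} and Proposition~\ref{prop:compare}. If $\calE$ has a Frobenius structure, it follows from Lemma~\ref{lem:hausdorff} for the $U_I$ and the spectral sequence of the open cover in rigid cohomology.
\end{proof}

\begin{remark}
For $F$-isocrystals, Poincar\'e duality \cite[Theorem~1.2.3]{ked} gives the same bound with compact supports. By excision, the sum of the compactly supported Betti numbers on any variety is then at most the sum of these bounds over a stratification by smooth quasi-projective varieties.
\end{remark}

\subsection{Singular subschemes of affine space}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
After a finite extension of $K$, and after replacing Frobenius by a power, we may use Dwork's $F$-isocrystal. Let $f_1, \dots, f_e$ be the equations of $Y$. On $\AAA^n \times \AAA^e$, with coordinates $(x,y)$, put
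\[
f = y_1f_1 + \dots + y_ef_e, \qquad \calG = \pr_1^*\calE \otimes \calL(f).
\]
Over the subscheme of $\AAA^n$ where $f_1 = \dots = f_{j-1} = 0$ and $f_j \neq 0$, we may use $f$ as a coordinate in place of $y_j$. There $\calG$ is an external product with the isocrystal $\calL(y)$ on $\AAA^1$, whose compactly supported cohomology vanishes. Over $Y$ we have $f = 0$. So excision and the K\"unneth formula \cite[Theorem~1.2.4]{ked} give
\[
H^{i+2e}_{c,\rig}(\AAA^{n+e}/K,\calG) \cong H^i_{c,\rig}(Y/K,\calE).
\]
By Poincar\'e duality and Lemma~\ref{lem:hausdorff}, it remains to bound $\sum_i b_i(\AAA^{n+e},\calG^\vee)$.

Give the variables $x$ weight $1$ and the variables $y$ weight $d$, and write $w_1, \dots, w_{n+e}$ for these weights. Compactify by the corresponding weighted projective space, with boundary divisor $Z$. Counting monomials gives $\vol(tZ) = t^{n+e}d^{-e}$. By Section~\ref{subsec:monomial}, both tensor factors of $\calG^\vee$ have radius at least $e^{-2ds}$ at $|\cdot|_{Z,s}$, so the breaks of $\calG^\vee$ along $Z$ are at most $2d$. Also $P_j = w_jZ$ and $C_j = -w_jZ$. Thus \eqref{eq:condition} holds with $D_l = Z$ and
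\[
\Delta_S = \Big\{a \geq 0: \sum_{j \notin S} w_ja_j + \sum_{j \in S} (2d-w_j)a_j \leq 1\Big\}.
\]
In this inequality, the coefficient belonging to a variable $x$ is $1$ or $2d-1$, and that belonging to a variable $y$ is $d$ in either case. Hence $(n+e)!\Vol(\Delta_S) \geq (2d-1)^{-n}d^{-e}$ for every $S$. Theorem~\ref{thm:count}, Lemma~\ref{lem:iterated} and Proposition~\ref{prop:compare} now give
\[
(2d-1)^{-n}d^{-e} \sum_i b_i(\AAA^{n+e},\calG^\vee) \leq r\,d^{-e},
\]
which is the desired bound.
\end{proof}

\end{document}
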